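\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title{Polynomial Bounds for Cohen--Macaulay Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\projdim}{pd}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\charact}{char}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}

\newtheorem{thm}{Theorem}
\newtheorem{question}[thm]{Question}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\begin{document}

\begin{abstract}
The projective dimension and the regularity of a nondegenerate projective
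variety are bounded in terms of its degree $e$, but, by work of McCullough
and Peeva, not by any polynomial in $e$. We prove that if the variety is
Cohen--Macaulay outside a finite set, then they are less than $e^2$ and
$e^4/2$, respectively, in every dimension and characteristic. The first
bound comes from a purity theorem, which also holds for local rings. In
characteristic zero, we show that there is no polynomial bound for
regularity once the Cohen--Macaulay property may fail along a single line.
We also construct normal Cohen--Macaulay threefolds in $\PP^5$ whose
regularity grows at least like $e^{3/2}$, so the Eisenbud--Goto conjecture
fails for such varieties.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $k$ be an algebraically closed field and let $X \subseteq \PP^{n+c}_k$
be a reduced closed subscheme of pure dimension $n \geq 1$, codimension
$c \geq 1$ and degree $e \geq 2$. Write $R = S/I$ for its homogeneous
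coordinate ring. We are interested in bounds for the projective dimension
and the (Castelnuovo--Mumford) regularity of $R$ over the polynomial ring
$S$ that do not involve the number of variables.

M.~Stillman asked for such a bound in terms of the number and the degrees
of the generators of an ideal, and C.~Huneke asked whether the number $N$ of
monomials occurring in the generators bounds the projective dimension.
Caviglia and Kummini~\cite{CK} showed that a bound of the latter kind would
have to be at least exponential in $N$. Ananyan and Hochster~\cite{AH}
answered Stillman's question affirmatively.

For a variety, the most natural invariant is the degree. Eisenbud and
Goto~\cite{EG} conjectured that $\reg R \leq e-c$. McCullough and
Peeva~\cite{MP} showed that no polynomial in $e$ bounds $\reg R$; their
construction, applied to the ideals of~\cite{BMN}, shows the same for
$\projdim R$. Further counterexamples are in~\cite{Choe,HK}. Bounds that
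depend only on $e$ do exist~\cite{CCMPV}, but the explicit one in~\cite{CLM}
grows like the Ackermann function. Smaller bounds are known when each
generator has few terms~\cite{CH}. On the other hand, for smooth complex
varieties of a fixed dimension the regularity is at most linear in
$e$~\cite{BM,BEL}, and there are similar results for some rational
singularities~\cite{CU,NP}. This suggests the following; compare the
introduction of~\cite{MPS}.

\begin{question}\label{qn:main}
Which local conditions on $X$ force $\projdim R$ and $\reg R$ to be bounded
by a polynomial in $e$?
\end{question}

We show that the Cohen--Macaulay property is enough, however bad the
singularities are in other respects. Let $\delta$ be the dimension of the
locus where $X$ is not Cohen--Macaulay, with $\delta = -1$ if it is empty.

\begin{thm}\label{thm:upper}
With notation as above, $\projdim R \leq ce + \delta$. If $\delta \leq 0$,
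then
\[
\reg R \leq c(e-1) + \min\{n,\, c(e-1)\} \left( \binom e2 - 1 \right).
\]
In particular, if $X$ is a variety that is Cohen--Macaulay outside a finite
set, then $\projdim R < e^2$ and $\reg R < e^4/2$.
\end{thm}

The earlier regularity bounds designed for Cohen--Macaulay schemes, such as
those in~\cite{MV}, involve a further parameter, namely a power of the
maximal ideal that annihilates the intermediate cohomology. The next theorem
shows that the hypothesis $\delta \leq 0$ cannot be relaxed, and that the
polynomial bounding regularity cannot be taken to be linear.

\begin{thm}\label{thm:lower}
Suppose that $\charact k = 0$, and let $d \geq 2$.
\begin{enumerate}
\item There is a normal Cohen--Macaulay threefold $X \subseteq \PP^5$ with
$e < (22d)^2$ and $\reg R > d^3$.
\item For every $n \geq 4$ there is an $n$-dimensional variety
$X \subseteq \PP^{n+2}$, Cohen--Macaulay outside a line, with
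$e < (n^2+1)^2d^2$ and $\reg R > d^n$.
\end{enumerate}
\end{thm}

As far as we know, none of the published counterexamples to the
Eisenbud--Goto conjecture is both normal and Cohen--Macaulay. Growth of the
order in~(2) was found by Choe~\cite{Choe}; the point here is that
$\delta \leq 1$. We do not determine the best exponents. For
Cohen--Macaulay threefolds, for instance, the exponent of $e$ in the
regularity bound lies between $3/2$ and $2$. The conjecture for smooth
varieties is not addressed.

The bound for projective dimension is proved in Sec.~\ref{sec:pd}. It follows
from a purity theorem: if $R$ is Cohen--Macaulay in codimension $c(e-1)$,
then it is Cohen--Macaulay. No grading is needed for this. Huneke~\cite{Hu}
reaches the same conclusion from Serre's condition $(S_e)$, which is a
hypothesis at primes of every height. The purity theorem may also be viewed
as an effective Babylonian tower theorem, in the sense of~\cite{BV,Fl}. Its
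proof combines flattening by the Hilbert scheme~\cite{RG} with the comparison
of height and analytic spread; see~\cite{Fa,EHU} for related bounds on
non-free loci of modules. In the same section we give a bound in terms of the
monomial support. In Sec.~\ref{sec:reg} we bound regularity by the method,
due to Gruson, Lazarsfeld and Peskine~\cite{GLP}, of complexes that are exact
outside a small set. The examples are in Sec.~\ref{sec:examples}.

A \emph{variety} is an integral closed subscheme that lies in no hyperplane;
for a variety, $c \leq e-1$. We call $X$ Cohen--Macaulay, or normal, when its
local rings are so. This is much weaker than asking the same of $R$. A ring
has a property \emph{in codimension $h$} if its localizations at all primes
of height at most $h$ have it.

\section{Projective Dimension}\label{sec:pd}

Let $H$ be the closure, in the Hilbert scheme of $\PP^c_k$, of the locus of
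reduced subschemes of length $e$. It is integral and projective, of dimension
$ce$. We use the standard fact that a finite local complete intersection
subscheme is smoothable, as one sees by adding general affine linear
functions to its local equations. Thus every such subscheme of length $e$,
over any extension field of $k$, is a point of $H$.

\begin{propn}\label{propn:purity}
Let $P$ be a regular domain containing $k$, and let $A$ be a reduced
$P$-algebra generated by $c$ elements. Suppose that $A$ is a finitely
generated torsion-free $P$-module of rank $e \geq 2$. Then every minimal
prime of the non-free locus of $A$ in $\Spec P$ has height at most $c(e-1)$.
\end{propn}

\begin{proof}
After localizing, we may assume that $(P,\fm)$ is local of dimension $h$,
that $A$ is not free, and that $A$ is locally free on
$U = \Spec P \setminus \{\fm\}$. We must show that $h \leq c(e-1)$.

The generators embed $\Spec A$ in $\Aff^c_P$. Being finite over $P$, it is
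closed in $\PP^c_P$, so it defines a morphism from $U$ to the Hilbert scheme.
The generic fiber of $A$ is a product of fields, hence a local complete
intersection. Since $U$ is integral, the morphism factors through $H$. Let
$Y \subseteq \Spec P \times_k H$ be the closure of its graph. Then $Y$ is
integral, and $f \colon Y \to \Spec P$ is projective and is an isomorphism
over $U$.

Let $\mathcal Z \subseteq \PP^c_Y$ be the pullback of the universal family.
It is flat over $Y$, so it is the scheme-theoretic closure of its generic
fiber. Hence
\begin{equation}\label{eqn:contained}
\mathcal Z \subseteq \Spec A \times_{\Spec P} Y.
\end{equation}
As $A$ is torsion-free, $\Spec A$ too is the closure of its generic fiber. If
$f$ were an isomorphism, we would have $\mathcal Z = \Spec A$, and $A$ would
be free. So $f$ is not an isomorphism.

Being projective and birational, $f$ is the blow-up of an ideal
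$\mathfrak a$. Since $P$ is factorial, we may assume that $\mathfrak a$ lies
in no prime of height one. It is locally principal on $U$, hence trivial on
$U$. Thus $\mathfrak a$ is $\fm$-primary, its analytic spread is $h$, and the
closed fiber of $f$ has dimension $h-1$.

Let $\kappa$ be an algebraic closure of $P/\fm$, and let
$\Phi \subseteq H_\kappa$ be the geometric closed fiber of $f$. By
\eqref{eqn:contained}, the subschemes parametrized by $\Phi$ are all
supported in one finite set $T \subseteq \Aff^c_\kappa$, the support of
$A \otimes_P \kappa$. Consider the morphism given by translation,
\[
\Aff^c_\kappa \times \Phi \longrightarrow H_\kappa, \qquad
(v, Z) \longmapsto v + Z.
\]
Its fibers are finite, because the support of $v+Z$ leaves only finitely many
choices for $v$. It is not dominant, because a general member of $H_\kappa$
contains two points whose difference is not a difference of points of $T$.
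Therefore $c + (h-1) < ce$.
\end{proof}

\begin{cor}\label{cor:purity}
Let $A$ be either the ring $R$, or a reduced equidimensional complete local
ring with coefficient field $k$, multiplicity $e \geq 2$ and embedding
dimension $\dim A + c$.
\begin{enumerate}
\item If $A$ is Cohen--Macaulay in codimension $c(e-1)$, then $A$ is
Cohen--Macaulay.
\item If $A$ is a complete intersection in codimension $ce$, then $A$ is a
complete intersection.
\end{enumerate}
\end{cor}

\begin{proof}
In the graded case, let $P \subseteq A$ be the polynomial ring on a linear
system of parameters. In the local case, let $P$ be the power series ring on
a minimal reduction of the maximal ideal, chosen to be part of a minimal set
of generators. In both cases $A$ is finite and torsion-free of rank $e$ over
$P$, and is generated by $c$ elements as a $P$-algebra. The primes of $A$ over
a prime $\fp$ of $P$ have the same height as $\fp$, and $A_\fp$ is free over
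$P_\fp$ if and only if $A$ is Cohen--Macaulay at all of them. So (1) follows
from Proposition~\ref{propn:purity}.

In (2), $A$ is free over $P$ by (1), and we get a morphism $\Spec P \to H$.
Let $H' \subseteq H$ be the closed set of subschemes that are not local
complete intersections. Since $P$ is regular, $\fp$ maps into $H'$ if and
only if $A$ fails to be a complete intersection at some prime over $\fp$.
Suppose that $\fp$ is minimal with this property, and let $z \in H'$ be its
image. Then the maximal ideal of $\cO_{H,z}$ generates a
$\fp P_\fp$-primary ideal. Hence $\dim P_\fp \leq \dim \cO_{H,z} \leq ce$,
contrary to the hypothesis.
\end{proof}

For example, if $X$ is a local complete intersection and $n \geq ce$, then $X$
is a complete intersection. For smooth complex varieties with
$n + c \geq 2ce$, this was proved in~\cite{BEL}.

\begin{cor}\label{cor:pd}
If $R$ is not Cohen--Macaulay, then $n \leq c(e-1) + \delta$. In all cases,
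$\projdim R \leq ce + \delta$.
\end{cor}

\begin{proof}
If $R$ is Cohen--Macaulay, then $\projdim R = c \leq ce - 1$. Otherwise the
non-Cohen--Macaulay locus of $\Spec R$ has dimension $\delta + 1$, hence
codimension $n - \delta$. This is at most $c(e-1)$ by
Corollary~\ref{cor:purity}. Since $\depth R \geq 1$, the Auslander--Buchsbaum
formula gives $\projdim R \leq n + c \leq ce + \delta$.
\end{proof}

Equality holds for the union of two disjoint $(c-1)$-planes in $\PP^{2c-1}$.

For Cohen--Macaulay varieties there is also a bound of the kind asked for
in~\cite[Question~1]{CK}, and it has a short proof.

\begin{propn}\label{propn:support}
Let $X$ be a Cohen--Macaulay variety, and suppose that $I$ is generated by
linear combinations of $N$ monomials. Then
$\projdim R \leq \binom{N}{\lfloor N/2 \rfloor}$.
\end{propn}

\begin{proof}
For a variable $x$, let $E_x$ be the set of those of the $N$ monomials that
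are divisible by $x$. Suppose that $E_{x'} \subseteq E_x$ for two distinct
variables. Modulo $x$, the generators do not involve $x'$, so $R/xR$ is a
polynomial ring $B[x']$. Since $x$ is a non-zerodivisor, $B[x']$ is
Cohen--Macaulay away from its homogeneous maximal ideal. In particular
$B[x', 1/x']$ is Cohen--Macaulay, and then so are $B$, $R/xR$ and $R$. Thus
$\projdim R = c \leq N$. If there is no such pair, Sperner's theorem bounds
the number of variables by $\binom{N}{\lfloor N/2 \rfloor}$.
\end{proof}

\section{Regularity}\label{sec:reg}

Let $P = k[x_0, \dots, x_n]$, with homogeneous maximal ideal $\fm$.

\begin{lemma}\label{lemma:complex}
Let $M$ be a finitely generated graded $P$-module, generated in degrees at
most $\rho$. Let $u_1, \dots, u_s$ be forms of degree $\gamma$ with
$\dim P/(u_1, \dots, u_s) \leq 1$. Suppose that each multiplication map
$u_j \colon M(-\gamma) \to M$ factors through a graded free module. Then, for
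$1 \leq q \leq n+1$,
\[
H^q_\fm(M)_t = 0 \quad \text{whenever} \quad
t + q > \rho + (n+1-q)(\gamma - 1).
\]
\end{lemma}

\begin{proof}
We construct graded modules $M_i$, free modules $F_i$ generated in degrees at
most $\rho + i\gamma$, and homogeneous maps
\[
\pi_i \colon F_i \to M_i, \qquad \iota_{ij} \colon M_i(-\gamma) \to F_i
\qquad \text{with} \quad \pi_i \iota_{ij} = u_j.
\]
Let $M_0 = M$, and let $\pi_0$ be a minimal free cover. The maps $\iota_{0j}$
exist because a map from a free module to $M$ lifts to $F_0$. Given the data
for $i$, put $M_{i+1} = \ker \pi_i$, $F_{i+1} = F_i(-\gamma)^{\oplus s}$ and
\[
\pi_{i+1}(v_1, \dots, v_s) = \sum_{j=1}^s
\bigl( u_j v_j - \iota_{ij} \pi_i (v_j) \bigr).
\]
This element is killed by $\pi_i$, so it lies in $M_{i+1}$. Let
$\iota_{i+1,j}$ be the inclusion of $M_{i+1}(-\gamma)$ in the $j$th summand of
$F_{i+1}$. Then $\pi_{i+1}\iota_{i+1,j} = u_j$, as required.

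Let $C_i$ be the image of $\pi_i$, so that $C_0 = M$. The module $M_i/C_i$ is
killed by every $u_j$, so it has dimension at most one. For
$1 \leq q \leq n$, it follows that
$H^{q+1}_\fm(C_{i+1}) \to H^{q+1}_\fm(M_{i+1})$ is surjective, while the
sequence $0 \to M_{i+1} \to F_i \to C_i \to 0$ embeds $H^q_\fm(C_i)$ in
$H^{q+1}_\fm(M_{i+1})$. Repeating this, we see that $H^q_\fm(M)$ is a
subquotient of $H^{n+1}_\fm(C_{n+1-q})$, which is a quotient of
$H^{n+1}_\fm(F_{n+1-q})$. The last module vanishes in degrees greater than
$\rho + (n+1-q)\gamma - n - 1$.
\end{proof}

\begin{propn}\label{propn:reg}
If $\delta \leq 0$, then
$\reg R \leq c(e-1) + n\left(\binom e2 - 1\right)$.
\end{propn}

\begin{proof}
Choose general coordinates $x_0, \dots, x_n, y_1, \dots, y_c$. Then $R$ is a
finite torsion-free $P$-module of rank $e$. It is generically \'etale over $P$,
since a general linear space of dimension $c$ meets $X$ in $e$ reduced points.
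Each $y_j$ satisfies its characteristic polynomial, which is monic of degree
$e$ and has coefficients in the normal ring $P$. So $R$ is generated over $P$
in degrees at most $\rho = c(e-1)$.

The double dual of $\bigwedge^e_P R$ is reflexive of rank one, so it is
$P(-\sigma)$ for some integer $\sigma$. Let
$\Delta \colon \bigwedge^e_P R \to P(-\sigma)$ be the natural map. It is an
isomorphism wherever $R$ is locally free, in particular in codimension one.
For homogeneous $b_1, \dots, b_e \in R$, we regard $\Delta(b_1, \dots, b_e)$
as a form of degree $\sum \deg b_i - \sigma$. The discriminant is the element
$D \in P$ for which
\[
\det \bigl( \Tr(b_ib_j) \bigr) = D \cdot \Delta(b_1, \dots, b_e)^2
\]
for all $b_1, \dots, b_e$. It is non-zero and homogeneous of degree $2\sigma$.
Hence $\sigma \geq 0$.

As $\delta \leq 0$, the sheaf on $\PP^n$ associated to $R$ is locally free
outside a finite set. Let $\xi$ be a closed point outside this set. The fiber
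over $\xi$ is a $k$-algebra of dimension $e$ generated by the $y_j$. In it,
the span of the monomials of degree at most $i$ increases strictly with $i$
until it is the whole algebra. So the fiber has a basis of monomials
$b_1, \dots, b_e$ with $\deg b_i \leq i-1$. The form
$u = \Delta(b_1, \dots, b_e)$ does not vanish at $\xi$, and has degree at most
$\gamma = \binom e2$. By Cramer's rule,
\[
u r = \sum_{i=1}^e \Delta(b_1, \dots, b_{i-1}, r, b_{i+1}, \dots, b_e)\, b_i
\qquad \text{for all } r \in R;
\]
this holds generically, and $R$ is torsion-free. Thus multiplication by $u$ on
$R$ factors through $\bigoplus_i P(-\deg b_i)$.

Multiplying $u$ by a power of a linear form that does not vanish at $\xi$, we
may assume that it has degree $\gamma$. As $\xi$ varies, finitely many of
these forms cut out a finite subset of $\PP^n$. Now apply
Lemma~\ref{lemma:complex}, noting that $H^0_\fm(R) = 0$.
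\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
The first bound is Corollary~\ref{cor:pd}. Let $\delta \leq 0$. If $R$ is
Cohen--Macaulay, an Artinian reduction has length $e$, so $\reg R \leq e-1$.
Otherwise $n \leq c(e-1)$ by Corollary~\ref{cor:pd}, and
Proposition~\ref{propn:reg} gives the second bound. That bound is at most
$c(e-1)\binom e2$. For a variety, use $c \leq e-1$.
\end{proof}

B\'ezout's theorem now gives singly exponential bounds in the setting of
Stillman's question.

\begin{cor}
If $\delta \leq 0$ and $I$ is generated in degrees at most $d$, then
$\projdim R \leq c\,d^c$ and $\reg R < c\,d^{3c}/2$. \qed
\end{cor}

\section{Main Examples}\label{sec:examples}

In this section $\charact k = 0$. For a sheaf $\mathcal F$ on projective
space, write $H^i_*(\mathcal F) = \bigoplus_j H^i(\mathcal F(j))$. Recall that
$H^1(\cI_X(j)) \neq 0$ implies $\reg R > j$.

Both examples start from an ideal that differs from its saturation in a high
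degree. Such ideals have been obtained by linkage before; see~\cite{CF}. We
pass to a scheme of small degree by a Bourbaki sequence. The construction is
classical, and the following lemma records what we need from it.

\begin{lemma}\label{lemma:bourbaki}
Let $J = (f_1, \dots, f_r)$, $r \geq 3$, be a homogeneous ideal defining a
subscheme $Z \subseteq \PP^{n+2}$, and let $\cN$ be the kernel of
$\bigoplus_i \cO(-\deg f_i) \to \cO$. Suppose that $\cN(m)$ is generated by
its global sections outside a closed set $\Sigma \supseteq Z$ of codimension
at least $3$. Put $t = (r-2)m - \sum_i \deg f_i$. Then $r-2$ general sections
give an exact sequence
\begin{equation}\label{eqn:bourbaki}
0 \longrightarrow \cO(-m)^{\oplus (r-2)} \longrightarrow \cN \longrightarrow
\cI_X(t) \longrightarrow 0,
\end{equation}
where:
\begin{enumerate}
\item $X$ is empty, or is reduced of pure codimension $2$ and of degree at
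most $(m+t)^2$;
\item the singular locus of $X \setminus \Sigma$ has codimension at least $6$
in $\PP^{n+2}$;
\item $X$ is Cohen--Macaulay at every point where $\cO_Z$ is zero or has
projective dimension at most $3$;
\item $H^1_*(\cI_X(t)) \cong J^{\mathrm{sat}}/J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Outside $\Sigma$, the sheaf $\cN(m)$ is a vector bundle of rank $r-1$,
generated by the sections in question. By transversality~\cite{Kl}, the
degeneracy scheme of $r-2$ general sections has codimension $2$ there, and is
smooth except where the rank drops by two. The latter happens in codimension
at least $6$.

Thus the first map in \eqref{eqn:bourbaki} is injective, and its cokernel
$\cM$ is locally free of rank one in codimension one. Since $\cN$ is
reflexive, $\depth \cM_x \geq \min\{2, \codim x - 1\}$ at every point $x$.
Hence $\cM$ is torsion-free. Its first Chern class is $t$, so $\cM = \cI_X(t)$
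with $\codim X \geq 2$. The same inequality shows that $X$ has no associated
point of codimension $3$ or more. By the Hilbert--Burch theorem,
$X \setminus \Sigma$ is the degeneracy scheme. This proves (2), and shows that
$X$ is reduced. The sheaf $\cI_X(m+t)$ is generated by its global sections
outside $\Sigma$, so two coprime forms of degree $m+t$ vanish on $X$. This
proves (1).

At a point as in (3), $\cN$ has projective dimension at most one, and hence so
does $\cI_X$. Finally, $H^1_*(\cI_X(t)) \cong H^1_*(\cN) \cong
J^{\mathrm{sat}}/J$.
\end{proof}

We now construct the threefold. Fix $d \geq 2$. Let $a, b, z_0, \dots, z_3$ be
coordinates on $\PP^5$, and let $\ell$ be the line $z_0 = \dots = z_3 = 0$.
Choose $d^2$ general lines $L_i$ in the $\PP^3$ with coordinates
$z_0, \dots, z_3$. The equations of $L_i$ define a $3$-plane
$\Lambda_i \subseteq \PP^5$, and $\Lambda_i \cap \Lambda_j = \ell$ for
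$i \neq j$. Choose $d^2$ forms $h_i \in k[a,b]$ of degree $d$ whose product is
squarefree, and let
\[
C_i = \Lambda_i \cap \{h_i = 0\}, \qquad C = C_1 \cup \dots \cup C_{d^2}.
\]
Each $C_i$ is a reduced surface of degree $d$ in a $3$-plane, and the $C_i$ are
pairwise disjoint. Therefore $C$ is a local complete intersection with
$\omega_C \cong \cO_C(d-4)$.

\begin{lemma}\label{lemma:surface}
The sheaf $\cI_C(4d)$ is generated by its global sections outside $\ell$, and
$H^1(\cI_C(d^3-2)) \neq 0$.
\end{lemma}

\begin{proof}
Hartshorne and Hirschowitz~\cite{HH} proved that, for general lines, the
restriction map $H^0(\cO_{\PP^3}(j)) \to \bigoplus_i H^0(\cO_{L_i}(j))$ has
maximal rank for every $j$. As $\binom{3d+3}{3} \geq d^2(3d+1)$, it is
surjective for $j = 3d$. So the ideal of $\bigcup L_i$ is $(3d+1)$-regular,
and is generated in degrees at most $3d+1 \leq 4d$. Outside $\ell$, its
generators cut out the disjoint union of the $\Lambda_i \setminus \ell$.

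Let $x \in \Lambda_i \setminus \ell$. By the same surjectivity, some form
$g(z)$ of degree $3d$ vanishes on every $L_j$ with $j \neq i$ and does not
vanish at $x$. Then $gh_i$ vanishes on $C$, and it cuts out $C_i$ in
$\Lambda_i$ near $x$. This proves the first assertion.

The line $\ell$ meets $C$ in $d^3$ points, $d$ on each $C_i$. Since the $C_i$
are disjoint and $d^3 - 2 \geq d-1$, sections of $\cO_C(d^3-2)$ take arbitrary
values at these points. But the forms of degree $d^3-2$ restrict on $\ell$ to
a space of dimension $d^3-1$. This proves the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(1)]
Let $f_1, f_2, f_3$ be general forms of degree $4d$ vanishing on $C$. By
Lemma~\ref{lemma:surface} and Bertini's theorem, they define a complete
intersection surface $W$ that is smooth outside $C \cup \ell$ and agrees with
$C$ at the generic points of $C$. Hence $W$ is reduced. Let $Z$ be the union
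of its components that do not lie in $C$.

We use the basic theorem on linkage~\cite{PS}: the residual $Z$ of a
Cohen--Macaulay scheme $C$ in a complete intersection $W$ of the same pure
dimension is Cohen--Macaulay, and $\cI_Z/\cI_W \cong \omega_C \otimes
\omega_W^{-1}$. Here $\omega_W = \cO_W(12d-6)$, so
\[
\cI_Z/\cI_W \cong \cO_C(-q), \qquad q = 11d-2.
\]
Since $H^1_*(\cI_W) = 0$, the section $1$ of $\cO_C$ lifts to a form $f_4$ of
degree $q$. The ideal $J = (f_1, f_2, f_3, f_4)$ defines $Z$, the ideal
$(f_1,f_2,f_3) : f_4$ is the homogeneous ideal of $C$, and
\begin{equation}\label{eqn:saturation}
J^{\mathrm{sat}}/J \cong
\operatorname{coker}\bigl( S \to H^0_*(\cO_C) \bigr)(-q) \cong
H^1_*(\cI_C)(-q).
\end{equation}

Taking the coefficient of $f_4$ maps the module of syzygies of $J$ onto the
ideal of $C$. The kernel is generated by the Koszul relations on
$f_1, f_2, f_3$, which have degree $8d$. By Lemma~\ref{lemma:surface}, the
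sheaf $\cN(m)$ is therefore generated by its global sections outside $\ell$,
for $m = q + 4d = 15d-2$.

Apply Lemma~\ref{lemma:bourbaki} with $\Sigma = Z \cup \ell$. We have
$t = 7d-2$, so $\deg X \leq (22d-4)^2$. By \eqref{eqn:saturation} and
Lemma~\ref{lemma:surface},
\[
H^1\bigl(\cI_X(t + q + d^3 - 2)\bigr) \neq 0.
\]
Hence $X$ is non-empty and $\reg R > d^3$. Moreover $X$ lies in no hyperplane,
for otherwise it would be a complete intersection. As $Z$ is Cohen--Macaulay
of codimension $3$, the threefold $X$ is Cohen--Macaulay everywhere, including
along $\ell$.

It remains to prove that $X$ is normal and irreducible. It is smooth outside
$Z \cup \ell$ by Lemma~\ref{lemma:bourbaki}(2). Before choosing the two general
sections, fix a point $x \notin C \cup \ell$ on each component of $Z$. Near
$x$, the ideal of $Z$ is generated by $f_1, f_2, f_3$, and their differentials
at $x$ are independent. So $\cN_x$ is the sum of $\cO_x$ and the module of
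syzygies of a regular sequence of length three:
\[
\cN_x \cong \cO_x^{4} / \cO_x \cdot (f_1, f_2, f_3, 0).
\]
The two sections take general values in $\cN_x \otimes k = k^4$. Thus
$k^3 \oplus 0$ maps onto the quotient of $k^4$ by their span. It follows that
$\cI_{X,x} \cong \cO_x^2/\cO_x \cdot (g_1, g_2)$, where $g_1, g_2$ vanish at
$x$ and have independent differentials there. By the Hilbert--Burch theorem,
$\cI_{X,x} = (g_1,g_2)$, so $X$ is smooth at $x$.

The singular locus of $X$ thus lies in $Z \cup \ell$ and contains no component
of $Z$, so it has dimension at most one. By Serre's criterion, $X$ is normal.
Its irreducible components are then disjoint. Since any two threefolds in
$\PP^5$ meet, $X$ is irreducible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(2)]
Let $a, b, z_0, \dots, z_n$ be coordinates on $\PP^{n+2}$, and let $\ell$ be the
line $z_0 = \dots = z_n = 0$. Let $f_1, \dots, f_n \in k[z_0, \dots, z_n]$ be
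general forms of degree $d$. They define a set $\Gamma$ of $d^n$ reduced points
of $\PP^n$. We may assume that $z_0$ vanishes nowhere on $\Gamma$, and that
$z_1/z_0$ takes distinct values $\lambda_p$ at the points $p \in \Gamma$. Let
\[
J = (f_1, \dots, f_n, \; z_1a - z_0b, \; z_0^{nd}).
\]
Its zero set is $\ell$.

For $j \geq n(d-1)$, dividing by $z_0^j$ and evaluating on $\Gamma$ identifies
the degree $j$ part of $k[z_0, \dots, z_n]/(f_1, \dots, f_n)$ with $k^\Gamma$.
Hence the part of $S/J$ of degree $nd$ in the variables $z_i$ is the cokernel
of the natural map
\[
k[a,b] \longrightarrow \bigoplus_{p \in \Gamma} k[a,b]/(\lambda_p a - b).
\]
By interpolation, this cokernel has dimension $\max\{0, d^n - i - 1\}$ in degree
$i$. The parts of $S/J$ of higher degree in the $z_i$ are quotients of it, and
they vanish from degree $2nd$ on. Together, all these parts form a submodule of
finite length. Therefore $J^{\mathrm{sat}}/J$ is non-zero in degree
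$nd + d^n - 2$.

Outside $\ell$, the sheaf $\cN$ is generated by Koszul relations, which have
degree at most $m = (n+1)d$. Apply Lemma~\ref{lemma:bourbaki} with
$\Sigma = \ell$. Here $t = (n^2-n)d - 2$. We obtain a reduced scheme $X$ that is
Cohen--Macaulay outside $\ell$, with $\deg X < (n^2+1)^2d^2$ and
$\reg R > d^n$. As before, $X$ lies in no hyperplane. Since $n \geq 4$, a
general $\PP^4$ misses both $\ell$ and the singular locus of
$X \setminus \ell$. It therefore meets $X$ in a smooth surface, which is
irreducible because any two surfaces in $\PP^4$ meet. Hence $X$ is irreducible.
\end{proof}

Letting $d$ tend to infinity, with $n$ large and fixed in the second example,
we obtain:

\begin{cor}
In characteristic zero, the regularity of normal Cohen--Macaulay threefolds in
$\PP^5$ is not bounded by any linear function of the degree. For an integer
$\delta_0 \geq -1$, the regularity of all varieties with
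$\delta \leq \delta_0$ is bounded by a polynomial in the degree if and only if
$\delta_0 \leq 0$. \qed
\end{cor}

\end{document}
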